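\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\X}{{\sf X}}
\newcommand{\W}{{\sf W}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\re}{\operatorname{Re}}

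\begin{document}
\title{Kontsevich-Zagier relations for exponential periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the function field version of the Kontsevich-Zagier conjecture for
exponential periods, over a base of any dimension. We also prove the conjecture
itself for a ring of numbers which contains all integrals of exponential
polynomials with algebraic coefficients over cubes. An appendix translates the
first result into a statement on motivic Galois groups.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $X$ be a smooth affine variety of dimension $n$ over $\Qb$, with a simple
normal crossing divisor $Y$, a regular function $f$, and an algebraic $n$-form
$\omega$. Let $\gamma$ be an $n$-chain with boundary in $Y$ along which $e^{-f}$
decays rapidly. The number
\[
 \int_\gamma e^{-f}\omega
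\]
is called an exponential period. Examples are the classical periods ($f=0$),
the number $e$, Euler's constant, and the values of Bessel functions.
(See \cite{BE}, \cite{HR} for the period pairing, \cite{FJ} for exponential
motives, and \cite{CHH} for a comparison of the definitions.)

Kontsevich-Zagier \cite{KZ} conjectured that all identities between classical
periods follow from linearity, change of variables and Stokes' formula.
They proposed to extend this to exponential periods \cite[\S 4.3]{KZ}, and
Fres\'an-Jossen \cite{FJ} gave the extension a precise form.
We recall the conjecture for numbers in \S\ref{int num} and the one for
functions in \S\ref{int fun}. Our results are stated in \S\ref{int main}.

\subsection{Relations between numbers}\label{int num}
For a subfield $L\subset\C$, let $\cP(L)$ be the algebra of formal exponential
periods over $L$. It is spanned by symbols $[X,Y,f;\omega,\gamma]$ subject only
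to the three rules above, and the symbol for $2\pi i$ is inverted
(Definition \ref{def formal}). Integration gives a homomorphism
\begin{equation}\label{con num}
 \per:\cP(\Qb)\longrightarrow\C .
\end{equation}
The conjecture says that it is injective. This would imply, for instance,
the algebraic independence of $e$ and $\pi$.

The known cases concern small dimensions or particular integrals.
For varieties of dimension zero, the conjecture is the Lindemann-Weierstrass
theorem. This case, and examples related to the Siegel-Shidlovskii theorem,
are discussed in \cite{FJ}. For $f=0$, Huber-W\"ustholz \cite{HW} settled the
case of linear relations between periods of cohomological degree one.

\subsection{Relations between functions}\label{int fun}
Let $k\subset\C$ be a countable algebraically closed field, $S$ a smooth
connected variety over $k$, and $K:=k(S)$. Fix a point $s\in S(\C)$ over the
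generic point, and regard $K$ as a subfield of $\C$ by means of $s$.
An exponential period over $K$ depends on a parameter in $S$.
Hence we have a homomorphism
\begin{equation}\label{con fun}
 \ev:\cP(K)\longrightarrow\cO^{\rm an}_{S,s}
\end{equation}
to the ring of holomorphic germs. The function field version of the conjecture
says that $\ev$ has no kernel other than the one forced by relations between
constants.

For $f=0$, this is a theorem of Ayoub \cite{Ay1}, \cite{Ay2}, and independently
of Nori (unpublished). See Bakker-Tsimerman \cite{BT} and Jacobsen \cite{Ja}
for later treatments. In terms of groups, it identifies the relative motivic
Galois group with the Zariski closure of the monodromy. That description fails
in the presence of a potential: the function $e^{-z}$ is transcendental and has
no monodromy. To our knowledge, the exponential case has not been proved.

\subsection{Main results}\label{int main}
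Let $X,Y,f,\omega$ be as at the beginning, and let $\lambda$ be a $\Qb$-linear
form on the untwisted de Rham cohomology $H^n_\dR(X,Y)$. The number
\begin{equation}\label{E value}
 \lambda(e^{-f}\omega)=\sum_{j\geq0}\frac{(-1)^j}{j!}\lambda(f^j\omega)
\end{equation}
has a natural lift to $\cP(\Qb)$. These lifts form a subalgebra $\cE$
(\S\ref{ss ring}). We prove the following:

\begin{theorem}[Theorems \ref{main fun} and \ref{main num}]\label{thm intro}\
\begin{enumerate}
\item The kernel of \eqref{con fun} is generated by the kernel of
$\per:\cP(k)\to\C$. Moreover, the induced homomorphism
$\cP(K)\otimes_{\cP(k)}\C\to\cO^{\rm an}_{S,s}$ is injective.
\item The restriction of \eqref{con num} to $\cE$ is injective.
\end{enumerate}
\end{theorem}

Part (1) settles the function field version. It implies that the relative
motivic Galois group of an exponential motive is its differential Galois group
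(Corollary \ref{galois}). Part (2) is an unconditional case of the conjecture
for numbers, with no bound on the dimension. For example, it applies to all
polynomial relations over $\Qb$ between the numbers
\[
 \int_{[0,1]^n}g\,e^{-f}\,dx_1\cdots dx_n
 \qquad(n\geq0,\ f,g\in\Qb[x_1,\dots,x_n]).
\]
The injectivity of \eqref{con num} on the whole of $\cP(\Qb)$ remains open.

As in the classical case, (1) rests on a theorem of the fixed part and on
semisimplicity. We obtain the former by integrating formal identities along
paths, and the latter from a theorem of Mochizuki \cite{Mo}.
For (2), we replace $f$ by $zf$. Beukers' refinement \cite{Be} of the
Siegel-Shidlovskii theorem, which builds on work of Andr\'e \cite{An3}, turns a
relation at $z=1$ into a relation between functions of $z$. Part (1) explains
such a relation only up to unknown relations between constants. We remove them
by a formal Cauchy formula at $z=0$, where the potential disappears.

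\section{Formal exponential periods}\label{se formal}
\subsection{Pairs with potential}
Let $L$ be a subfield of $\C$. Varieties are quasi-projective and may be
reducible. A \emph{pair} over $L$ is a tuple $\X=(X,Y,f)$ of a variety $X$,
a closed subvariety $Y$, and $f\in\cO(X)$. A morphism $h:\X\to\X'$ is a
morphism of varieties with $h(Y)\subset Y'$ and $f=f'\circ h$.
We use the same letter for a potential and its restrictions.

The rapid decay homology of $\X$ is
\[
 H_n^\rd(\X):=H_n\bigl(X(\C),\,Y(\C)\cup\{\re f\geq r\};\Q\bigr)\qquad(r\gg0).
\]
To define $H^n_\dR(\X)$, take compatible proper hypercoverings
$Y_\bullet\to X_\bullet$ with smooth terms, as in \cite{De3}, and the relative
hypercohomology of $(\Omega^\bullet,d-df\wedge)$. If $X$ is smooth and affine
and $Y$ is a simple normal crossing divisor, it is computed by the complex
$\Omega^\bullet(X,Y)$ of global forms whose pull-back to each component of $Y$
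is zero.

Both theories are functorial and satisfy the K\"unneth formula for
\[
 \X\times\X':=(X\times X',\,Y\times X'\cup X\times Y',\,f+f').
\]
They satisfy excision: a proper morphism of pairs with $Y=h^{-1}(Y')$ and
$X\setminus Y\simeq X'\setminus Y'$ induces isomorphisms.
A \emph{triple} $Z\subset Y\subset X$ gives long exact sequences, whose
connecting maps are denoted by $\partial_*$ and $\partial^*$.
Integration gives a pairing
$\langle\ ,\ \rangle:H^n_\dR(\X)\times H_n^\rd(\X)\to\C$, which is perfect
over $\C$ and compatible with these structures
(\cite{HR}, \cite{FJ}, \cite{CHH}).

\subsection{Definition of formal periods}
\begin{definition}\label{def formal}
Let $\cP^+(L)$ be the quotient of
$\bigoplus_{\X,n}H^n_\dR(\X)\otimes_\Q H_n^\rd(\X)$ by the relations
\begin{align}
 h^*\omega\otimes\gamma&=\omega\otimes h_*\gamma
   &&\text{for all morphisms }h,\label{R1}\\
 \partial^*\omega\otimes\gamma&=\omega\otimes\partial_*\gamma
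   &&\text{for all triples}.\label{R2}
\end{align}
The class of $\omega\otimes\gamma$ is called a symbol, and is denoted by
$[\X;\omega,\gamma]$ or $[\omega,\gamma]$. The formula
$[\omega,\gamma][\omega',\gamma']:=[\omega\times\omega',\gamma\times\gamma']$
makes $\cP^+(L)$ a commutative $L$-algebra. We put
\[
 \varpi:=[\Gm,\{1\},0;du/u,S^1],\qquad \cP(L):=\cP^+(L)[\varpi^{-1}].
\]
\end{definition}

We have the homomorphism $\per:\cP(L)\to\C$ given by
$[\omega,\gamma]\mapsto\langle\omega,\gamma\rangle$, and a homomorphism
$\cP(L)\to\cP(L')$ for $L\subset L'$.

\begin{lemma}\label{single}
Finitely many elements of $\cP(L)$ can be written as
$\varpi^{-N}[\X;\omega,\gamma_\nu]$ with the same $N$, $\X$ and $\omega$.
\end{lemma}
\begin{proof}
By \eqref{R2} and \eqref{R1}, we have $[\A^1,\{0,1\},0;dx,[0,1]]=1$.
Multiplying by this symbol, we may assume that all symbols involved have the
same degree. Take the disjoint union of their pairs, let $\omega$ be the direct
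sum of their de Rham classes, and apply \eqref{R1} to the inclusions.
\end{proof}

\subsection{Formal period matrices}
Outside the appendix, we use only the following fact from the theory of
exponential motives. It expresses that these motives form a Tannakian category
(see \S\ref{ss torsor}).

\begin{theorem}[Fres\'an-Jossen \cite{FJ}]\label{invertible}
Let $(w_i)$ be a basis of $H^n_\dR(\X)$ and $(\epsilon_j)$ a basis of
$H_n^\rd(\X)$. Then the matrix $([w_i,\epsilon_j])$ is invertible over
$\cP(L)$.\qed
\end{theorem}

Extending a linearly independent family to a basis, we obtain:

\begin{corollary}\label{independent}
Let $\epsilon_1,\dots,\epsilon_r\in H^\rd_n(\X)$ be linearly independent, and
let $c_j\in\cP(L)$. If $\sum_jc_j[w,\epsilon_j]=0$ for all
$w\in H^n_\dR(\X)$, then all $c_j$ are zero.\qed
\end{corollary}

\section{Families of exponential periods}\label{se family}
In this section, $k$, $S$, $K$ and $s$ are as in \S\ref{int fun}.

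\subsection{Gauss-Manin connections}
\subsubsection{Models}
Finitely many pairs, morphisms, triples and de Rham classes over $K$ extend
over a dense affine open subset $U\subset S$. We keep the same notation for
the extensions.

\begin{lemma}\label{model}
If $U$ is small enough, each of the given pairs $\X$ has the following
properties.
\begin{enumerate}
\item The relative de Rham cohomology $\cH^n(\X)$ is a free $\cO(U)$-module of
finite rank, and commutes with base change. It carries the Gauss-Manin
connection $\nabla$, which is compatible with $h^*$, $\partial^*$ and products.
\item Let $\delta$ be a path in $U(\C)$, and $(X_\delta,Y_\delta)$ the
pull-back to $[0,1]$. For $r\gg0$, the inclusion of each fiber into
$(X_\delta,Y_\delta\cup\{\re f\geq r\})$ is an isomorphism on homology.
The groups $H^\rd_n(\X_u)$, $u\in U(\C)$, form a local system.
\end{enumerate}
\end{lemma}
\begin{proof}
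Choose hypercoverings for the pairs, and compatible ones for each morphism and
triple. Truncate them far above the degrees under consideration. We may assume
that they extend over $U$ with terms smooth over $U$. Using affine coverings,
we compute $\cH^\bullet(\X)$ by a bounded complex of flat $\cO(U)$-modules.
The connection is constructed as in \cite{KO}. Since direct images preserve
holonomicity, the cohomology modules are holonomic. Hence they are free of
finite rank after shrinking $U$, and then they commute with base change.

For (2), we use generic topological triviality \cite{Ve}. We may assume that
$(X,Y)$ is a locally trivial fibration over $U(\C)$. Through $f$, it is also a
locally trivial fibration over the complement of a hypersurface
$B\subset U\times\A^1$. Shrink $U$ so that $B$ is finite over $U$.
Over a compact subset of $U(\C)$, the half plane $\{\re t\geq r\}$ then misses
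$B$ for $r\gg0$. Thus the inclusion of a fiber is a homotopy equivalence for
$X_\delta$, for $Y_\delta$, and for their intersections with
$\{\re f\geq r\}$. The same holds over small balls. The Mayer-Vietoris
sequence gives the claim.
\end{proof}

We always take $U$ as in this lemma.

\subsubsection{Derivations}
For $\xi\in\operatorname{Der}_k(K)$, put
$\xi[\omega,\gamma]:=[\nabla_\xi\omega,\gamma]$. By Lemma \ref{model} (1), this
defines a derivation of $\cP(K)$ which kills the image of $\cP(k)$.
Let $\gamma_u$ denote the parallel transport of $\gamma$.
The homomorphism \eqref{con fun} is given by
\[
 \ev[\omega,\gamma]:=\bigl(u\mapsto\langle\omega_u,\gamma_u\rangle\bigr).
\]
It commutes with the derivations, because the period pairing is horizontal
\cite{HR}. The value of $\ev(I)$ at $s$ is $\per(I)$.

\subsection{Integration along paths}\label{ss int}
Let $k\subset L\subset\C$ be a field. Let $T$ be a smooth, geometrically
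connected, affine curve over $L$, with a $k$-morphism $T\to U$.
Take $a,b\in T(L)$, possibly equal, and a path $\delta$ in $T(\C)$ from $a$
to $b$. Put $\Sigma:=\{a,b\}$. For a pair $\X$ over $U$, we consider the pair
\[
 \X^\Sigma:=(X_T,\,Y_T\cup X_\Sigma,\,f)
\]
over $L$, where the subscripts denote base changes.

\subsubsection{Construction}
\begin{lemma}\label{kappa}
There are maps
\[
 \kappa:\Omega^1(T)\otimes_{\cO(U)}\cH^n(\X)\to H^{n+1}_\dR(\X^\Sigma),\qquad
 \tau:H^\rd_n(\X_b)\to H^\rd_{n+1}(\X^\Sigma)
\]
with the following properties.
\begin{enumerate}
\item Both commute with morphisms, and with products on the right by classes of
pairs over $k$. Both anticommute with connecting maps.
\item The map $\kappa$ is surjective.
\item For the triple $Y_T\subset Y_T\cup X_\Sigma\subset X_T$, we have
$\kappa(\nabla\omega)=\partial^*(\omega_{|\Sigma})$ and
$\partial_*\tau(\gamma_b)=\gamma_b-\gamma_a$, where $\gamma_a$ and $\gamma_b$
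correspond under transport along $\delta$.
\item We have $\langle\kappa(\eta\otimes\omega),\tau(\gamma_b)\rangle
=\int_\delta\langle\omega_u,\gamma_u\rangle\,\eta$.
\end{enumerate}
\end{lemma}

In (1), a triple $Z\subset Y\subset X$ is sent to
$Z_T\cup X_\Sigma\subset Y_T\cup X_\Sigma\subset X_T$. There and in (3), groups
are identified by excision. These identifications come from morphisms of pairs,
so they do not change symbols.

\begin{proof}
Pull back to $T$ the coverings in the proof of Lemma \ref{model}. Let $C$ be the
resulting complex of forms over $L$, which computes $H_\dR(X_T,Y_T,f)$, and
$C_{\rm rel}$ the complex of forms relative to $T$. Let $J\subset\cO(T)$ be the
ideal of $\Sigma$. The quotient $C_{\rm rel}/JC_{\rm rel}$ computes the
cohomology of the fibers over $\Sigma$. Hence
$C':=\operatorname{Ker}(C\to C_{\rm rel}/JC_{\rm rel})$ computes
$H_\dR(\X^\Sigma)$. We have an exact sequence
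\[
 0\longrightarrow\Omega^1(T)\otimes C_{\rm rel}[-1]\longrightarrow C'
 \longrightarrow JC_{\rm rel}\longrightarrow0 .
\]
Its first map $\eta\otimes\omega\mapsto\eta\wedge\omega$ defines $\kappa$.
Its connecting map is $\nabla$, restricted to the sections which vanish on
$\Sigma$. A horizontal section vanishing at a point is zero, which gives (2).
If $\tilde\omega\in C$ lifts a cocycle $\omega$ of $C_{\rm rel}$, then the
differential of $\tilde\omega$ represents both $\kappa(\nabla\omega)$ and
$\partial^*(\omega_{|\Sigma})$.

By Lemma \ref{model} (2), the homology of $X_\delta$ relative to $Y_\delta$,
$\{\re f\geq r\}$ and the two end fibers contains a unique class with boundary
$\gamma_b-\gamma_a$. It is the chain swept out by the $\gamma_u$, with the
interval as the first factor. Define $\tau(\gamma_b)$ as its image in
$X_T(\C)$. This completes (3).

Both constructions are natural. In each of them, a connecting map passes one
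factor of degree one, which gives the sign in (1). Finally, (4) is Fubini's
theorem for $e^{-f}\eta\wedge\omega$ on the swept-out chain, applied on the
smooth terms of the coverings.
\end{proof}

Fix also a path in $U(\C)$ from $s$ to the image of $b$. For a cycle $\gamma$
of a pair over $K$, let $\gamma_b$ be its transport along this path. For
$\eta\in\Omega^1(T)$, put
\[
 \int_\delta(\omega,\gamma)\,\eta
 :=[\X^\Sigma;\kappa(\eta\otimes\omega),\tau(\gamma_b)]\in\cP(L).
\]
If $\nabla\omega=\sum_i\eta_i\otimes\omega_i$, then Lemma \ref{kappa} (3) and
\eqref{R2} give the Newton-Leibniz formula
\begin{equation}\label{NL}
 \sum_i\int_\delta(\omega_i,\gamma)\,\eta_i
 =[\omega_b,\gamma_b]-[\omega_a,\gamma_a].
\end{equation}

\subsubsection{Integration of formal identities}
\begin{proposition}\label{integrate}
Assume that $\sum_jc_j[\omega_j,\gamma_j]=0$ in $\cP(K)$, with $c_j\in\cP(k)$.
If $U$ is small enough, then for all $L$, $T$, paths and $\eta$ as above, we
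have
\[
 \sum_jc_j\int_\delta(\omega_j,\gamma_j)\,\eta=0\quad\text{in }\cP(L).
\]
\end{proposition}
\begin{proof}
After multiplying by a power of $\varpi$, each $c_j$ is a symbol and the
identity holds in $\cP^+(K)$. Since $\kappa$ and $\tau$ commute with products
by classes over $k$, we may absorb $c_j$ into $[\omega_j,\gamma_j]$.
Then $\sum_j\omega_j\otimes\gamma_j$ is a finite sum of relations \eqref{R1}
and \eqref{R2}. Choose $U$ for all the data occurring in this sum.
The modules $\cH^n(\X)$ are free, so the equality already holds in
$\bigoplus\cH^n(\X)\otimes_\Q H_n^\rd(\X)$.

Apply the additive map
$\omega\otimes\gamma\mapsto\kappa(\eta\otimes\omega)\otimes\tau(\gamma_b)$.
By Lemma \ref{kappa} (1), it sends a relation \eqref{R1} to a relation
\eqref{R1}, and a relation \eqref{R2} to the negative of a relation \eqref{R2}.
\end{proof}

\subsection{Horizontal formal periods}
The following is our form of the theorem of the fixed part.

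\begin{theorem}\label{fixed}
Let $I\in\cP(K)$ be killed by all $\xi\in\operatorname{Der}_k(K)$.
Then $I$ lies in the image of $\cP(k)$.
\end{theorem}
\begin{proof}
We may assume that $\dim S>0$ and, by Lemma \ref{single}, that
$I=[\omega,\gamma]$. Take a basis $(\eta_i)$ of $\Omega^1_{K/k}$ and write
$\nabla\omega=\sum_i\eta_i\otimes\omega_i$. The assumption says that
$[\omega_i,\gamma]=0$ for all $i$. Choose $U$ so that the $\eta_i$ are regular
and Proposition \ref{integrate} applies to these identities.

Put $L:=K$. Let $b\in U(K)$ be the tautological point, whose underlying complex
point is $s$, and take any $a\in U(k)$. By Bertini's theorem, there is a smooth
geometrically connected curve $T\subset U_K$ through $a$ and $b$.
Take a path $\delta$ from $a$ to $b$, and the constant path at $s$.
The left hand side of \eqref{NL} vanishes. Hence
$I=[\omega_b,\gamma_b]=[\omega_a,\gamma_a]$, and the last symbol is defined
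over $k$.
\end{proof}

\begin{corollary}\label{horizontal}
Let $\W$ and $\X$ be pairs over $K$, and
$\theta:H^m_\dR(\W)\to H^n_\dR(\X)$ a horizontal $K$-linear map.
Let $(\epsilon_j)$ be a basis of $H^\rd_m(\W)$. For every
$\gamma\in H_n^\rd(\X)$, there are $c_j\in\cP(k)$ such that
\[
 [\theta w,\gamma]=\sum_jc_j[w,\epsilon_j]
 \qquad\text{for all }w\in H^m_\dR(\W).
\]
\end{corollary}
\begin{proof}
Both sides are $K$-linear in $w$. By Theorem \ref{invertible}, the equation has
a solution $c_j\in\cP(K)$. Apply a derivation $\xi$, and subtract the equation
for $\nabla_\xi w$. Since $\theta$ is horizontal, we get
$\sum_j\xi(c_j)[w,\epsilon_j]=0$ for all $w$. Thus $\xi(c_j)=0$ by Corollary
\ref{independent}, and Theorem \ref{fixed} applies.
\end{proof}

\subsection{Subconnections}
By a connection, we mean a finite dimensional $K$-vector space with an
integrable connection relative to $k$. We call it \emph{geometric} if it is of
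the form $H^n_\dR(\X)$. We call it \emph{pure} if it is of the form
$H^n_\dR(X,\emptyset,f)$, where $X$ is smooth and connected and
$f:X\to\A^1_K$ is proper.

\subsubsection{Pure connections}
We use the following theorem of Mochizuki \cite{Mo}: for a projective morphism
of smooth complex algebraic varieties, the cohomology modules of the direct
image of a semisimple holonomic $\mathcal D$-module are semisimple.

\begin{lemma}\label{pure}
A pure connection is semisimple, and its dual is pure.
\end{lemma}
\begin{proof}
Choose a smooth projective $\overline X\supset X$ such that $f$ extends to a
morphism $\overline X\to\mathbb P^1$ and $D:=\overline X\setminus X$ is a
normal crossing divisor. Since $f$ is proper on $X$, we have
$D=f^{-1}(\infty)$. Extend these data over $U$, and extend the scalars to $\C$.
Consider the holonomic module $\mathcal L_f:=\cO(*D)e^{-f}$ on the total space.

Near a point of $D$, we can write $f=x_1^{-e_1}\cdots x_l^{-e_l}=x^{-e}$ with
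all $e_i>0$. The formula
\[
 x_1\partial_{x_1}(x^Ne^{-f})=N_1x^Ne^{-f}+e_1x^{N-e}e^{-f}\qquad(N\in\Z^l)
\]
shows that every $x^Ne^{-f}$ generates $\mathcal L_f$ locally.
Hence $\mathcal L_f$ has no nonzero quotient supported on $D$, and it clearly
has no such submodule. It is therefore the minimal extension of a connection of
rank one. In particular it is semisimple, and its dual is $\mathcal L_{-f}$.

By Mochizuki's theorem, $\cH^n(X,\emptyset,f)\otimes_k\C$ is semisimple.
By duality for proper direct images, its dual is
$\cH^{2\dim X-n}(X,\emptyset,-f)\otimes_k\C$. The formation of horizontal
homomorphisms commutes with extension of the constants, so both statements
descend to $k$.
\end{proof}

\begin{lemma}\label{devissage}
Every simple subquotient of a geometric connection is a subquotient of a pure
connection.
\end{lemma}
\begin{proof}
We use induction on $\dim X$. All exact sequences below are horizontal.
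By the exact sequence of the pair, we may assume that $Y=\emptyset$.
Take a resolution $\pi:\widetilde X\to X$ which is an isomorphism outside a
nowhere dense closed subset $Z$. Excision identifies the cohomology of $(X,Z)$
with that of $(\widetilde X,\pi^{-1}Z)$. By induction, we may thus assume that
$X$ is smooth and connected.

Embed $X$ as the complement of a simple normal crossing divisor in a smooth
variety $X'$ on which $f$ is regular and proper. The cohomology of $X'$ is pure.
Remove the components of the divisor one at a time. In each Gysin sequence, the
third term is the cohomology of a smooth variety of smaller dimension, to which
the induction hypothesis applies.
\end{proof}

\subsubsection{Images of geometric connections}
The use of determinants in the next proof is familiar from the study of
monodromy groups in Hodge theory (\cite{De2}, \cite{An2}).

\begin{proposition}\label{image}
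Every subconnection $V$ of a geometric connection $M$ is the image of a
horizontal map from a geometric connection to $M$.
\end{proposition}
\begin{proof}
Let $\mathcal Q$ be the class of quotients of geometric connections.
By the K\"unneth formula, it is closed under tensor products, and hence under
exterior powers. Let $\Lambda$ be a subquotient of rank one of a geometric
connection. By Lemmas \ref{pure} and \ref{devissage}, both $\Lambda$ and
$\Lambda^\vee$ are direct summands of pure connections, so they belong to
$\mathcal Q$. This applies to $\det M$ and $\det V$.

Let $m$ and $r$ be the ranks of $M$ and $V$. We may assume that $r>0$.
We have $M^\vee\simeq\bigwedge^{m-1}M\otimes(\det M)^\vee\in\mathcal Q$.
Hence its quotient $V^\vee$ is in $\mathcal Q$, and so is
$V\simeq\bigwedge^{r-1}V^\vee\otimes\det V$.
\end{proof}

\subsection{Main theorem for functions}
\begin{theorem}\label{main fun}
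The homomorphism $\cP(K)\otimes_{\cP(k)}\C\to\cO^{\rm an}_{S,s}$ is injective.
The kernel of $\ev$ is generated by the kernel of $\per:\cP(k)\to\C$.
\end{theorem}
\begin{proof}
By Lemma \ref{single}, an element in the kernel of the first homomorphism is,
up to a unit, of the form
\[
 I=\sum_\nu[\X;\omega,\gamma_\nu]\otimes t_\nu\qquad(t_\nu\in\C).
\]
Let $V\subset H^n_\dR(\X)$ be the set of all $v$ with
$\sum_\nu t_\nu\ev[v,\gamma_\nu]=0$. It is a subconnection containing $\omega$.
By Proposition \ref{image}, it is the image of a horizontal map
$\theta:H^m_\dR(\W)\to H^n_\dR(\X)$. Corollary \ref{horizontal} gives
$c_{\nu j}\in\cP(k)$ with
$[\theta w,\gamma_\nu]=\sum_jc_{\nu j}[w,\epsilon_j]$.
Evaluating at $s$, we obtain
\[
 \sum_j\Bigl(\sum_\nu t_\nu\per(c_{\nu j})\Bigr)\langle w,\epsilon_j\rangle=0
 \qquad\text{for all }w.
\]
The pairing is perfect, so $\sum_\nu t_\nu\per(c_{\nu j})=0$ for each $j$.
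Take $w_0$ with $\theta w_0=\omega$. Then
\[
 I=\sum_j[w_0,\epsilon_j]\otimes\sum_\nu t_\nu\per(c_{\nu j})=0 .
\]
If $\ev[\omega,\gamma]=0$, the same argument with a single cycle gives
$[\omega,\gamma]=\sum_jc_j[w_0,\epsilon_j]$ with $\per(c_j)=0$.
This is the second claim.
\end{proof}

\section{Values of $E$-functions}\label{se num}
In this section, we put $k:=\Qb$, $S:=\A^1$ and $K:=k(z)$.
Let $X$ be a smooth affine variety of pure dimension $n$ over $k$, with a simple
normal crossing divisor $Y$ and $f\in\cO(X)$.

\subsection{The algebra $\cE$}\label{ss ring}
Let $(\sigma_i)$ be a basis of $H_n(X(\C),Y(\C);\Q)$. These cycles are compact,
so they define rapid decay cycles for every potential. Let $\lambda$ be a
$k$-linear form on $H^n_\dR(X,Y,0)$. By Theorem \ref{invertible}, there are
unique $a_i\in\cP(k)$ such that
\begin{equation}\label{lambda}
 \lambda(\omega)=\sum_ia_i[X,Y,0;\omega,\sigma_i]
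 \qquad\text{for all }\omega\in\Omega^n(X).
\end{equation}

\begin{definition}
For $\omega\in\Omega^n(X)$, we put
\[
 \{f,\omega,\lambda\}:=\sum_ia_i[X,Y,f;\omega,\sigma_i]\in\cP(k).
\]
Let $\cE$ be the set of these elements, for all $X,Y,f,\omega$ and $\lambda$.
\end{definition}

Expanding $e^{-f}$ on the compact cycles, we see that
$\per\{f,\omega,\lambda\}$ is the number \eqref{E value}. The set $\cE$
contains $k$. It is closed under products by the K\"unneth formula, and under
sums by the construction in Lemma \ref{single}.

\subsection{A formal Cauchy formula}
Consider the pair $\X:=(X_K,Y_K,zf)$. An element $m\in\Omega^n(X)[z]$ defines
a class in $H^n_\dR(\X)$. The operator $\nabla_{d/dz}$ is induced by
\[
 Dm:=\frac{dm}{dz}-fm .
\]
Take $z_0\in k$ and an open set $U\subset\A^1\setminus\{z_0\}$ as in Lemma
\ref{model}. Let $\ell$ be a positively oriented circle around $z_0$, based at
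a point $a\in U(k)$, such that $z_0$ is the only point of the closed disk
outside $U$. We apply \S\ref{ss int} with $L=k$, $T=U$ and $\delta=\ell$.

\begin{lemma}\label{cauchy}
For $\sigma\in H_n(X(\C),Y(\C);\Q)$ and $\eta\in\Omega^1(U)$, we have
\[
 \int_\ell(m,\sigma)\,\eta=\varpi\sum_{j\geq0}
 \frac{\operatorname{Res}_{z_0}\bigl((z-z_0)^j\eta\bigr)}{j!}\,
 [X,Y,z_0f;(D^jm)(z_0),\sigma]
\]
in $\cP(k)$.
\end{lemma}
\begin{proof}
The cycle $\sigma$ is invariant under transport. The left hand side is the
symbol of the form $\eta\wedge m$ and the cycle $\ell\times\sigma$ on $U\times X$, with potential $zf$.
By \eqref{R1}, we may take it relative to $U\times Y$ alone.
Put $u:=z-z_0$. By linearity, there are three cases.

Assume that $\eta$ is regular at $z_0$. The form extends to
$(U\cup\{z_0\})\times X$, where $\ell\times\sigma$ is a relative boundary.
Hence the symbol is zero by \eqref{R1}.

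Assume that $\eta=du/u$. By the first case, we may replace $m$ by
$\omega:=m(z_0)$. By \eqref{R1}, we may replace $U$ by $\Gm=\{u\neq0\}$.
On $\A^1_t\times\Gm\times X$, consider the potential $F:=(z_0+tu)f$ and the
form $\beta:=u^{-1}du\wedge\omega$. We have
\[
 (d-dF\wedge)\beta=-f\,dt\wedge du\wedge\omega .
\]
Apply \eqref{R2} to $\beta$ and the chain $[0,1]\times\ell\times\sigma$.
It shows that
\[
 [\beta_{|t=1},\ell\times\sigma]-[\beta_{|t=0},\ell\times\sigma]
 =[-f\,dt\wedge du\wedge\omega,\ [0,1]\times\ell\times\sigma].
\]
The form and the potential on the right are regular along $u=0$, so this symbol
vanishes as in the first case. The term at $t=1$ is our integral, and the term
at $t=0$ is $\varpi[X,Y,z_0f;\omega,\sigma]$.

Assume that $\eta=u^{-j-1}du$ with $j\geq1$. Apply \eqref{NL} to $u^{-j}m$.
Its right hand side is zero, and we get
\[
 j\int_\ell(m,\sigma)\,u^{-j-1}du=\int_\ell(Dm,\sigma)\,u^{-j}du .
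\]
The claim follows by induction on $j$.
\end{proof}

\subsection{Taylor series at the origin}
For $m\in\Omega^n(X)[z]$, put
\[
 E(m):=\lambda(e^{-zf}m)
 =\sum_{j\geq0}\lambda\bigl((D^jm)(0)\bigr)\frac{z^j}{j!}\in k[[z]].
\]
The map $E$ is $k[z]$-linear, and $E(Dm)=E(m)'$. For $v\in H^n_\dR(\X)$, put
\[
 I(v):=\sum_ia_i[\X;v,\sigma_i]\in\cP(K).
\]

\begin{proposition}\label{taylor}
If $E(m)=0$, then $I(m)=0$.
\end{proposition}
\begin{proof}
Let $V\subset H^n_\dR(\X)$ be the $K$-span of the classes of elements of
$\operatorname{Ker}E$. It is a subconnection. By Proposition \ref{image} and
Corollary \ref{horizontal}, there are a horizontal surjection
$\theta:H^p_\dR(\W)\to V$ and $c_j\in\cP(k)$ such that
\begin{equation}\label{cj}
 I(\theta w)=\sum_jc_j[w,\epsilon_j]\qquad\text{for all }w,
\end{equation}
where $(\epsilon_j)$ is a basis of $H^\rd_p(\W)$. It is enough to show that all
$c_j$ vanish.

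Take a basis $(w_l)$ of $H^p_\dR(\W)$, and write each $\theta w_l$ as a
$K$-linear combination of elements of $\operatorname{Ker}E$. Choose
$U\subset\Gm$ so that the coefficients are regular, $(w_l)$ is a basis of
$\cH^p(\W)$, and Proposition \ref{integrate} applies to \eqref{cj} for each
$w_l$. Let $\ell$ be a small circle around $0$.

For $m'\in\operatorname{Ker}E$ and $\eta\in\Omega^1(U)$, Lemma \ref{cauchy}
with $z_0=0$ and \eqref{lambda} give
\[
 \sum_ia_i\int_\ell(m',\sigma_i)\,\eta
 =\varpi\sum_{j\geq 0}\frac{\operatorname{Res}_0(z^j\eta)}{j!}\,
 \lambda\bigl((D^jm')(0)\bigr)=0 .
\]
Therefore, integrating \eqref{cj} along $\ell$, we obtain
\[
 \sum_jc_j\bigl[\kappa(\eta\otimes w_l),\tau(\epsilon_j)\bigr]=0
 \qquad\text{for all }\eta\text{ and }l.
\]
Here the $\epsilon_j$ have been transported to the base point of $\ell$.
The map $\kappa$ is surjective. By Corollary \ref{independent}, it remains to
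show that $\tau$ is injective.

Assume that $\tau(\epsilon)=0$. By Lemma \ref{kappa} (4), we have
$\int_\ell\langle w_l,\epsilon_z\rangle z^\nu dz=0$ for all $\nu\in\Z$.
The function $\langle w_l,\epsilon_z\rangle$ is continuous on the interval
parametrizing $\ell$, and all its Fourier coefficients vanish. Hence it is zero
for every $l$, and $\epsilon=0$ since the pairing is perfect.
\end{proof}

\subsection{Specialization}
Recall that a series $\sum b_jz^j\in k[[z]]$ which satisfies a nonzero linear
differential equation over $k(z)$ is a $G$-function if the conjugates of $b_j$,
and the common denominator of $b_0,\dots,b_j$, grow at most exponentially.
In that case, $\sum b_jz^j/j!$ is called an $E$-function.

\begin{lemma}\label{Efun}
For $\omega\in\Omega^n(X)$, there are
$\omega_1=\omega,\omega_2,\dots,\omega_r\in\Omega^n(X)$ such that the
$E(\omega_i)$ are $E$-functions, and form a solution of a system $y'=Ay$ with
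$A\in M_r(k[z,z^{-1}])$.
\end{lemma}
\begin{proof}
For $|t|\gg0$, we have
\[
 \sum_{j\geq0}\lambda(f^j\omega)t^{-j-1}
 =\sum_i\per(a_i)\int_{\sigma_i}\frac{\omega}{t-f}.
\]
This is a solution of the Gauss-Manin connection of $X\setminus f^{-1}(t)$
relative to $Y$, with zero potential. By the proof of Lemma \ref{devissage},
the simple factors of this connection occur in the cohomology of smooth
projective varieties over $k(t)$. A power series over $k$ which is killed by a
product of factors of Picard-Fuchs operators is a $G$-function
\cite[Chapter V, Appendix]{An1}. We apply this in the variable $1/t$.
It follows that $E(\omega)$ is an $E$-function for every $\omega$.

The map $E$ factors through
\[
 \mathcal M:=\Omega^n(X)[z]\big/(d-z\,df\wedge)\,\Omega^{n-1}(X,Y)[z].
\]
Resolve $\Omega^\bullet(X,Y)$ by the de Rham complexes of $X$ and of the
intersections of components of $Y$. We see that $\mathcal M$ is an iterated
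extension of subquotients of Fourier transforms of Gauss-Manin systems of $f$.
These systems are regular holonomic on $\A^1$, including at infinity, so their
Fourier transforms have no singularity on $\Gm$ \cite{Ma}.
Thus $\mathcal M[z^{-1}]$ is finitely generated over $k[z,z^{-1}]$.
Complete $\omega$ to a finite set of generators taken from $\Omega^n(X)$.
\end{proof}

\begin{theorem}[{Beukers \cite[Theorem 1.3]{Be}, linear case}]\label{beukers}
Let $E_1,\dots,E_r$ be $E$-functions which form a solution of $y'=Ay$ with
$A\in M_r(k(z))$. Let $z_0\in k\setminus\{0\}$ not be a pole of $A$.
If $\sum_ib_iE_i(z_0)=0$ with $b_i\in k$, then there are $q_i\in k[z]$ such
that $\sum_iq_iE_i=0$ and $q_i(z_0)=b_i$.\qed
\end{theorem}

\subsection{Main theorem for numbers}
\begin{theorem}\label{main num}
The homomorphism $\per:\cE\to\C$ is injective.
\end{theorem}
\begin{proof}
Assume that $\per\{f,\omega,\lambda\}=0$, that is, $E(\omega)(1)=0$.
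By Lemma \ref{Efun} and Theorem \ref{beukers}, there is
$m=\sum_iq_i\omega_i\in\Omega^n(X)[z]$ with $E(m)=0$ and $m(1)=\omega$.
Proposition \ref{taylor} gives
\[
 \sum_ia_i[\X;m,\sigma_i]=0\quad\text{in }\cP(K).
\]
The relations which produce this identity may degenerate at $z=1$, so we do not
substitute directly. Instead, we use Proposition \ref{integrate} to integrate
it against $dz/(z-1)$ along a small circle around $1$.
By Lemma \ref{cauchy}, the result is $\varpi\{f,\omega,\lambda\}=0$.
Since $\varpi$ is invertible, the theorem follows.
\end{proof}

\subsection{Examples}
\subsubsection{Cubes and tori}
Let $X=\A^p\times\Gm^q$, with coordinates $x_i$ and $y_j$. Let $Y$ be the
divisor $\prod_ix_i(1-x_i)=0$, and put
\[
 \sigma:=[0,1]^p\times(S^1)^q,\qquad
 \omega_0:=dx_1\wedge\dots\wedge dx_p\wedge
 \frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_q}{y_q}.
\]
The group $H^{p+q}_\dR(X,Y,0)$ is spanned by $\omega_0$, and
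$[X,Y,0;\omega_0,\sigma]=\varpi^q$. Hence
$\varpi^{-q}[X,Y,f;g\omega_0,\sigma]$ belongs to $\cE$ for all
$f,g\in\cO(X)$. Since $\cE$ is an algebra, we obtain:

\begin{corollary}\label{cubes}
Every polynomial relation over $\Qb$ between the numbers
\[
 \frac1{(2\pi i)^q}\int_{[0,1]^p\times(S^1)^q}g\,e^{-f}\omega_0
 \qquad\bigl(p,q\geq0,\ f,g\in\Qb[x,y^{\pm1}]\bigr)
\]
holds between the corresponding formal periods.\qed
\end{corollary}

For $p=q=0$, these are the numbers in the Lindemann-Weierstrass theorem.
For $p=0$ and $q=1$, they include the values of the Bessel functions $J_\nu$,
$\nu\in\Z$, at algebraic points.

\subsubsection{Arbitrary compact cycles}
Let $(\omega_j)$ be a basis of $H^n_\dR(X,Y,0)$, with dual basis $(\lambda_j)$.
For every compact cycle $\sigma$, inverting \eqref{lambda} gives
\begin{equation}\label{compact}
 [X,Y,f;\omega,\sigma]=\sum_j\{f,\omega,\lambda_j\}\,[X,Y,0;\omega_j,\sigma].
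\end{equation}

\begin{corollary}
If $\int_\sigma e^{-f}\omega=0$ for all $\sigma\in H_n(X(\C),Y(\C);\Q)$, then
$[X,Y,f;\omega,\sigma]=0$ in $\cP(\Qb)$ for all such $\sigma$.
\end{corollary}
\begin{proof}
The assumption implies that $\per\{f,\omega,\lambda_j\}=0$ for all $j$.
Apply Theorem \ref{main num} and \eqref{compact}.
\end{proof}

\appendix
\section{Relation to exponential motives}
\subsection{The period torsor}\label{ss torsor}
Fres\'an-Jossen \cite{FJ} apply Nori's construction to the rapid decay
cohomology of pairs over $L$, with the morphisms and triples of
\S\ref{se formal} and with Tate twists. They prove that the resulting category
$\mathbf M^{\exp}(L)$ is neutral Tannakian over $\Q$, and that twisted de Rham
cohomology defines a second fiber functor on it. Let $G_L$ be the Tannaka group
for the Betti realization.

By the general formalism of diagram categories \cite[Chapters 8 and 13]{HMS},
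Definition \ref{def formal} is the presentation of the algebra of matrix
coefficients of these two functors. In other words,
$\operatorname{Spec}\cP(L)$ is the $G_L$-torsor of tensor isomorphisms between
them. The matrix in Theorem \ref{invertible} represents the universal
isomorphism.

\subsection{Relative Galois groups}
Let $k$ and $K$ be as in \S\ref{int fun}, and let $N$ be the kernel of
$G_K\to G_k$. For $M\in\mathbf M^{\exp}(K)$, let $N_M$ be the image of $N$ in
the automorphism group of the Betti realization of $M$. It is called the
relative motivic Galois group of $M$.

\begin{corollary}\label{galois}
The group $N_M\otimes\C$ is the differential Galois group of the connection
$M_\dR$ over $\C(S)$. In particular, the field generated by the period
functions of $M$ has transcendence degree $\dim N_M$ over $\C(S)$.
\end{corollary}
\begin{proof}
Let $R$ be the localization of the $K\otimes_k\C$-algebra
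$\cP(K)\otimes_{\cP(k)}\C$ to $\C(S)$. By Theorem \ref{main fun}, it embeds
into the field of meromorphic germs at $s$. The scheme $\operatorname{Spec}R$
parametrizes the tensor isomorphisms which agree with the period isomorphism on
motives over $k$. It is nonempty, so it is an $N$-torsor over $\C(S)$.

Let $R_M\subset R$ be the $\C(S)$-subalgebra generated by the entries of the
period matrix $\Pi$ of $M$ and by $(\det\Pi)^{-1}$. It is the coordinate ring
of the induced $N_M$-torsor. By the embedding, it is also the Picard-Vessiot
ring of $M_\dR$. The group $N_M(\C)$ acts on $R_M$ through the cycles, hence by
differential automorphisms. Conversely, a differential automorphism sends $\Pi$
to $\Pi g$ for a constant matrix $g$. Both $\Pi$ and $\Pi g$ are points of the
torsor, so $g\in N_M(\C)$.
\end{proof}

\end{document}
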